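# Deterministic Dynamic Maximal Matching up to One Extra Edge per Component, in Polylogarithmic Worst-Case Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic fully dynamic algorithm that maintains, in any $n$-vertex graph, vertex-disjoint paths of one or two edges that touch every edge of the graph. Its worst-case update time is $\mathrm{poly}\log n$. If only one-edge paths are allowed, this is the maximal matching problem, for which the best published deterministic bound is $n^{1/2+o(1)}$ amortized.

The main ingredient is a rounding theorem that loses no saturated vertex. Given a dynamic fractional assignment in a bipartite graph with right loads at most $1-\gamma$, we maintain a matching that covers *every* left vertex of load at least $1$, deterministically and in $\mathrm{poly}(\log n/\gamma)$ worst-case time. In particular, this solves the degree-gap matching problem of Bernstein, Bhattacharya, Kiss and Saranurak in polylogarithmic time for polylogarithmic $1/\gamma$. Their deterministic solution is decremental and amortized, and takes polynomial time per deletion.

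## 1 Introduction

A matching is *maximal* if its vertices form a vertex cover. We study how fast such an object can be maintained deterministically under edge insertions and deletions.

**Dynamic Maximal Matching.** Against an oblivious adversary, logarithmic [BGS11] and even constant [Sol16] amortized update time is possible. Deterministically, the $O(\sqrt m)$ bound of [NS13] was long the best known, and it is linear in $n$ on dense graphs. Bernstein, Bhattacharya, Kiss and Saranurak [BBKS25] obtained the first sublinear bound, $\tilde O(n^{8/9})$. Chuzhoy, Khanna and Song [CKS26] improved it to $n^{1/2+o(1)}$. Both bounds are amortized.

**Success in Dynamic Rounding.** The fractional problem is much better understood. An approximately maximal fractional matching can be maintained deterministically in polylogarithmic worst-case time [BHN17]. A line of work rounds dynamic fractional matchings to integral ones of nearly the same size [ACC+18, Waj20, BK21, BKSW24]. Related work maintains matchings that are maximal outside a small set of vertices [CS18].

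**The Barrier.** These roundings may drop a small fraction of the vertices, and dropping a single vertex can destroy a vertex cover. Maximality calls for a guarantee about *all* vertices in a prescribed set.

The cleanest form of this task is isolated in [BBKS25]. A bipartite graph has a *degree gap* if its right degrees are at most $(1-\gamma)X$, and the goal is to match all left vertices of degree at least $X$. Random alternating walks solve this quickly. The deterministic algorithm of [BBKS25, Lemma 5.1] handles only deletions, in $\tilde O(\Delta\sqrt n/\gamma^{3/2})$ amortized time each, where $\Delta$ is the maximum degree. It is the bottleneck of their deterministic result, and they ask for a faster one.

We remove the polynomial dependence on both $n$ and $\Delta$, and we allow insertions and arbitrary weights. For edge weights $x$, write $x(v)$ for the total weight at a vertex $v$.

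**Theorem 1.1.** *Let $\gamma\in(0,1)$. Consider an $n$-vertex bipartite graph with weights $x_e\in[0,1]$, where each update changes one weight and every right vertex always satisfies $x(v)\le 1-\gamma$. There is a deterministic algorithm that explicitly maintains a matching in the support of $x$ covering every left vertex $u$ with $x(u)\ge1$. Its worst-case update time is $\mathrm{poly}(\log n/\gamma)$.*

Giving every edge weight $1/X$ yields the following.

**Corollary 1.2.** *In a fully dynamic bipartite graph with right degrees at most $(1-\gamma)X$, a matching that covers all left vertices of degree at least $X\ge 1$ can be maintained deterministically in $\mathrm{poly}(\log n/\gamma)$ worst-case update time.*

Our second result makes no assumption on the graph.

**Theorem 1.3.** *There is a deterministic fully dynamic algorithm with $\mathrm{poly}\log n$ worst-case update time that, in any $n$-vertex graph, explicitly maintains a set of vertex-disjoint paths, each with one or two edges, whose vertices form a vertex cover.*

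Thus one extra edge per component suffices to bring the deterministic update time down to polylogarithmic, even in the worst case.

These results fall short of a deterministic polylogarithmic algorithm for maximal matching itself, which we leave open. Also, our polynomial in $1/\gamma$ has large degree. Corollary 1.2 gives the $\tilde O(m/\gamma)$ total time requested in [BBKS25] only when $1/\gamma$ is polylogarithmic, and it does not improve their exponent for maximal matching.

### Techniques

**Previous Techniques.** Slack guarantees augmenting paths of logarithmic length, but a search of that depth can visit the whole graph even when degrees are constant. The deterministic algorithm of [BBKS25] guides the search with distance labels. A deletion can free a vertex and lower many labels at once, so that algorithm must rebuild periodically.

**A Bird's-Eye View of Our Algorithm.** We use no distance labels. The algorithm has two parts.

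1. In bounded-degree graphs, we maintain a fractional solution supported on a *forest*. In such a forest, a short augmenting path can be followed without any search.
2. We reduce arbitrary degrees to polylogarithmic ones through a chain of sparsifiers. Each sparsifier amplifies the number of changes it receives, so a direct composition is too slow. We arrange that every level passes on the *same* bounded number of changes.

**Ideas from Earlier Work.** Locally balanced assignments come from dynamic edge orientation [KKPS14, SW20, CCH+24]. Cancelling cycles to obtain a forest is classical [LST90]. Christiansen and Rotenberg [CR22] did this dynamically for balanced fractional orientations, and rounded the forest at an additive loss in out-degree. We cannot afford any additive loss, so we round by augmentation instead. Our scheduling uses the zeroing game of Dietz and Sleator [DS87]. Bauwens and Zimand [BZ22] study a related problem in expanders where assignments cannot be changed, and obtain polylogarithmic time with logarithmic load.

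**Organization.** Sections 2 and 3 collect basic tools, and Section 4 gives an overview. Section 5 treats bounded degrees and Section 6 gives the sparsifier. Sections 7 and 8 prove Theorems 1.1 and 1.3.

## 2 Preliminaries

**Basic Notation.** A bipartite graph has sides $L$ and $R$. Graphs are initially empty, and input weights have $O(\log n)$ bits. Sets and priority queues are stored in balanced search trees, so each access takes logarithmic worst-case time.

**Dynamic Trees.** We use top trees in the following standard form.

**Lemma 2.1** ([AHLT05]). *A forest in a bipartite graph, with an integer value on each edge, supports the following operations deterministically in $O(\log n)$ worst-case time:*

- *link, cut, test connectivity, and read or set a value;*
- *return the number of vertices on either side of an edge;*
- *on the path from one vertex to another, find a minimum-value edge among those traversed from $R$ to $L$;*
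- *on such a path, subtract $\delta$ from the edges traversed from $R$ to $L$ and add $\delta$ to the others.*

For the last two operations, each cluster stores one minimum and one pending addition per direction.

**The Zeroing Game.**

**Lemma 2.2** ([DS87]). *Consider $N$ nonnegative counters, initially zero. In each round an adversary increases them by at most $F$ in total, and may also decrease them. Then a largest counter is reset to zero. No counter ever exceeds $F(2+\ln N)$.*

*Proof.* Let $a_k$ be the average of the $k$ largest counters after a round, and let $a_k'$ be its value after the next round. We have $a_k'\le a_{k+1}+F/(k+1)$ for $k<N$, and $a_N'\le(1-1/N)(a_N+F/N)$. By induction, $a_k\le F(1+\sum_{j=k+1}^N 1/j)$. Hence $a_1\le F(1+\ln N)$, and a counter gains at most $F$ more within a round. ∎

## 3 Balanced Assignments

Both parts of the algorithm use the following primitive. Each *item* has a nonempty list of *options*, which are bins, and is assigned to one of them. The *load* $\ell(b)$ is the number of items assigned to bin $b$.

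An option $b$ of an item is *admissible* if $\ell(b)\le\ell(b')+1$ for all options $b'$ of that item. The assignment is *balanced* if every item is assigned to an admissible option. Removing an option that an item is not using preserves balance.

**Lemma 3.1.** *Given a balanced assignment of maximum load at most $h$, we can insert or delete an item and restore balance with at most $h$ moves of other items. Exactly one bin changes its load. The procedure inspects at most $h+1$ bins, the items having them as options, and the options of those items.*

*Proof.* Throughout, $\ell$ denotes the loads before the operation.

*Insertion.* Place the new item at an option $b$ that minimizes $\ell$. If no item at $b$ has an option $b'$ with $\ell(b')=\ell(b)-1$, stop. The assignment is then balanced. Otherwise remove such an item from $b$, which restores the loads to $\ell$, and insert that item in the same way. The value $\ell(b)$ strictly decreases in each round.

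*Deletion.* Suppose the loads equal $\ell$ except that bin $b$ is one short, and every item is at an option that is admissible for $\ell$. This holds right after the deletion. If no item with option $b$ is at a bin $b'$ with $\ell(b')=\ell(b)+1$, the assignment is balanced. Otherwise move such an item to $b$. All its options have $\ell$-value at least $\ell(b')-1=\ell(b)$, so $b$ is admissible for it. Continue with $b'$ in place of $b$. The value $\ell(b)$ strictly increases in each round. ∎

**Lemma 3.2.** *Suppose there are at most $N$ items, and every set $S$ of items has at least $|S|/\rho$ distinct bins among its options. For every $\epsilon\in(0,1]$, a balanced assignment has maximum load at most $(1+\epsilon)\rho+1+2\epsilon^{-1}\ln N$.*

*Proof.* Let $B_i$ be the set of bins of load at least $i$. These bins hold at least $i|B_i|$ items, and all options of those items lie in $B_{i-1}$. Thus $i|B_i|\le\rho|B_{i-1}|$.

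Put $i_0=\lceil(1+\epsilon)\rho\rceil$. For $i>i_0$ we get $|B_{i-1}|\ge(1+\epsilon)|B_i|$. If the maximum load is $h\ge i_0$, then $N\ge|B_{i_0}|\ge(1+\epsilon)^{h-i_0}$. The bound follows from $\ln(1+\epsilon)\ge\epsilon/2$. ∎

## 4 Overview

**Bounded Degrees.** Split each left vertex into $K$ tokens and keep the tokens balanced among its neighbors. By Lemma 3.2, no right vertex holds more than $(1-\eta)K$ tokens, where $\eta=\Theta(\gamma)$. Shifting tokens around a cycle changes no load, so we can keep the support acyclic while staying balanced.

Now follow an alternating path in this forest, away from a free left vertex. Where the forest branches, enter the smaller subtree. Where it does not branch, the slack forces the number of tokens on successive matched edges to drop by $\eta K$. The path therefore ends at a free right vertex after $O(\log n/\gamma)$ steps.

**Reducing Degrees.** To divide degrees by $Q$, group the edges at each left vertex into blocks of size $Q$ and choose one edge per block in a balanced way. One operation on a block changes $O(P)$ choices, where $P$ is polylogarithmic and *does not depend on $Q$*.

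If the next level reacted to each of these changes, $k$ levels would cost $P^k$. We avoid this in two ways.

- An edge that the previous level stops offering is still an edge of the graph, so a block that has chosen it may keep it.
- A block can lose a small fraction of its other edges before it needs attention.

Taking $Q$ much larger than $P$, each level then needs only five block operations per update.

**General Graphs.** Theorem 1.1 maps every vertex of a vertex cover to a neighbor, with each vertex hit at most twice. A parity rule of logarithmic depth turns this map into short paths.

## 5 Left-Perfect Matching in Bounded-Degree Graphs

**Lemma 5.1.** *Let $\gamma\in(0,1]$, and consider $n$ vertices split into $L$ and $R$. An update either activates a vertex $u\in L$ together with a set $\Gamma(u)\subseteq R$ of at most $d$ neighbors, or deactivates it. Suppose that at all times:*

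- *each right vertex lies in at most $d$ sets $\Gamma(u)$ with $u$ active;*
- *every set $S$ of active vertices satisfies $|\Gamma(S)|\ge(1+\gamma)|S|$.*

*Then a matching covering all active vertices can be maintained deterministically in $\mathrm{poly}(d,\log n,1/\gamma)$ worst-case update time.*

### 5.1 Invariants

Let $\eta=\gamma/8$. Choose an integer $K=O(\gamma^{-2}\log(n/\gamma))$ with $1+8\gamma^{-1}\ln(nK)\le\eta K$.

Each active vertex $u$ owns $K$ tokens, which are items with options $\Gamma(u)$. Let $y_{uv}$ be the number of tokens of $u$ at $v$. Call the edge $uv$ *admissible* if $v$ is an admissible option for these tokens. We maintain three invariants.

1. The assignment of tokens is balanced.
2. $T$ is a forest of admissible edges that contains every edge with $y_{uv}>0$.
3. $M\subseteq T$ is a matching that covers all active vertices.

The values of $y$ on $T$ are stored using Lemma 2.1.

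Apply Lemma 3.2 with $\rho=K/(1+\gamma)\le(1-\gamma/2)K$ and $\epsilon=\gamma/4$. It shows that every balanced assignment of these tokens, or of a subset of them, satisfies
$$\ell(v)\le(1-\gamma/4)K+\eta K=(1-\eta)K\qquad\text{for all }v\in R.\tag{1}$$

### 5.2 Finding an Augmenting Path

**Claim 5.2.** *Suppose invariants 1 and 2 hold, $M\subseteq T$ is a matching, and $u_0$ is active and free. Then an augmenting path from $u_0$ in $T$ can be found in $\mathrm{poly}(d,\log n,1/\gamma)$ time.*

*Proof.* Regard the tree containing $u_0$ as rooted at $u_0$. We walk downwards through left vertices $u_0,u_1,\dots$, where each $u_i$ with $i\ge1$ is matched to its parent. Let $p_i$ be the value of $y$ on the parent edge of $u_i$, with $p_0=0$.

By (1), $p_i<K$. So $u_i$ has a child $v$ with $y_{u_iv}>0$. Among such children, choose $v$ with the smallest subtree. The edge $u_iv$ is not in $M$. If $v$ is free, we are done. Otherwise its mate is a neighbor in $T$ other than its parent $u_i$. The mate is therefore a child of $v$, and we call it $u_{i+1}$.

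It remains to bound the number of steps.

- If $u_i$ has at least two children with positive $y$, the step at least halves the size of the current subtree. There are at most $\log_2n$ such steps.
- If $v$ is the only such child, then $y_{u_iv}=K-p_i$. By (1),
$$p_{i+1}\le(1-\eta)K-(K-p_i)=p_i-\eta K.$$
Since $0\le p_i<K$, at most $1+1/\eta$ such steps occur in a row.

The walk thus has $O(\log n/\gamma)$ steps, and each takes $O(d\log n)$ time. ∎

### 5.3 Handling an Update

*Proof of Lemma 5.1.* When $u$ is activated or deactivated, we perform four steps.

1. Insert or delete the $K$ tokens of $u$ using Lemma 3.1. By (1), this takes $O(K^2)$ token moves and changes the loads of at most $K$ bins. Positive values outside $T$ are temporarily stored in a list.
2. Remove from $T$ the edges of $u$ if it was deactivated, and all edges that are no longer admissible. All these edges have $y=0$. Admissibility can change only at a left neighbor of a bin whose load changed, so there are $O(Kd^2)$ edges to examine.
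3. Process the $O(K^2)$ edges $e\notin T$ with $y_e>0$ one at a time. If $e$ closes no cycle, add it to $T$. Otherwise, label the edges of its even cycle alternately $-$ and $+$, with $e$ labelled $-$. Let $\delta$ be the smallest value of an edge labelled $-$. Subtract $\delta$ on the $-$ edges and add $\delta$ on the $+$ edges. Replace $T$ by $T+e-f$, where $f$ is one $-$ edge whose value is now zero, possibly $e$ itself.
4. Remove from $M$ the edges that left $T$. Then match each free active vertex using Claim 5.2.

Step 3 preserves all loads and the number of tokens of each left vertex. It moves tokens only onto edges of $T$, which are admissible. The edge $e$ is also admissible, because $y_e>0$. Hence invariants 1 and 2 hold after step 3, and invariant 3 holds after step 4.

Each edge in step 3 costs $O(\log n)$ time by Lemma 2.1. Only $O(Kd^2+K^2)$ edges leave $T$, which bounds the number of augmentations. Every step therefore takes $\mathrm{poly}(d,K,\log n)$ time. ∎

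## 6 Sparsification with Worst-Case Update Time

In this section $G=(L,R,E)$ is a bipartite multigraph with at most $N$ edges, and an update inserts or deletes one edge. Fix $\epsilon\in(0,1/8]$ and set
$$\lambda=2+\ln N,\qquad P=\lceil2\lambda/\epsilon^2\rceil,\qquad F=20P,\qquad Q=\lceil2F\lambda/\epsilon\rceil.\tag{2}$$

**Lemma 6.1.** *Let $k\ge0$, and suppose all right degrees in $G$ are at most $Q^{k+1}$. We can deterministically maintain $H\subseteq E$ with*
$$\deg_H(u)\ge\deg_G(u)/Q^k-4\quad(u\in L),\qquad\deg_H(v)\le(1+7\epsilon)^kQ\quad(v\in R),$$
*in $\mathrm{poly}(Q,k)$ worst-case update time.*

Call a changing set $A\subseteq E$ a *stream* if each update of $G$ changes at most $F$ of its members, not counting the edge deleted from $G$. An edge that leaves $A$ but stays in $G$ is *withdrawn*. The next lemma turns a stream into a sparser stream with the same $F$.

**Lemma 6.2.** *Let $A$ be a stream whose right degrees are at most $Y$, where $Y\ge Q^2$. Given the updates of $G$ and the changes to $A$, we can deterministically maintain a stream $A'\subseteq E$ with*
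$$\deg_{A'}(u)\ge\deg_A(u)/Q-2\quad(u\in L),\qquad\deg_{A'}(v)\le(1+7\epsilon)Y/Q\quad(v\in R),$$
*in $\mathrm{poly}(Q)$ worst-case update time.*

Note that $A'$ need not be a subset of $A$.

*Proof of Lemma 6.1.* The set $A_0=E$ is a stream. For $0\le j<k$, obtain $A_{j+1}$ from $A_j$ using Lemma 6.2 with $Y=(1+7\epsilon)^jQ^{k+1-j}\ge Q^2$. Let $H=A_k$. The additive losses on the left sum to at most $2(1+1/Q+1/Q^2+\cdots)\le4$. ∎

The rest of this section proves Lemma 6.2.

### 6.1 The Data Structure

We *store* the edges of $A\cup A'$ and organize them at both endpoints.

**Bins.** Each right vertex has $\lceil(1+\epsilon)Y/(PQ)\rceil$ bins, each with $PQ$ slots. Every stored edge occupies one slot at its right endpoint for as long as it is stored. Slots are allocated on demand from a counter and a free list.

**Blocks and Pools.** Each stored edge lies either in the *pool* of its left endpoint or in one *block* of that endpoint. A block is formed from $Q$ edges of the pool and never gains an edge afterwards. Its *damage* is the number of edges it has lost.

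**Chosen Edges.** Each block is an item whose options are the bins containing its edges. We keep the assignment of blocks to bins balanced using Lemma 3.1. Each block has one *chosen* edge, which lies in its assigned bin. The set $A'$ consists of the chosen edges.

To *discard* an edge is to free its slot and remove it from its pool or block.

### 6.2 Handling an Update

1. If the edge deleted from $G$ is stored, discard it. If it was chosen, do so by deleting its block from the assignment and inserting the block again without this edge.
2. Discard every withdrawn edge that is not chosen. Then, for each edge that entered $A$ and is not already stored, allocate a slot and put the edge in its pool.
3. Take a block of largest damage, if any block exists. Delete it from the assignment and return its edges that lie in $A$ to the pool. If that pool now has at least $Q$ edges, form a new block from it.
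4. Take a largest pool. If it has at least $Q$ edges, form a new block from it.

After each insertion or deletion of an item, we also discard every edge outside $A$ that has just ceased to be chosen. Thus a withdrawal never forces a block to move.

### 6.3 Analysis

**Claim 6.3.** *At all times, every block has damage at most $\epsilon Q$. After each insertion or deletion of an item, every bin has load at most $(1+4\epsilon)P$.*

*Proof.* We prove both statements together by induction over time.

Suppose the damage bound holds. Each block then has at least $(1-\epsilon)Q$ edges, and each bin contains at most $PQ$ edges. There are at most $N$ blocks, so Lemma 3.2 applies with $\rho=P/(1-\epsilon)$. By (2), the maximum load is at most
$$\frac{1+\epsilon}{1-\epsilon}P+\frac{2\lambda}{\epsilon}\le(1+4\epsilon)P.$$

Now suppose the load bound has held so far. By Lemma 3.1, each insertion or deletion of an item changes the chosen edge of at most $2P$ blocks. From one execution of step 3 to the next, there are at most five such operations. In this period, blocks lose:

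- at most one edge deleted from $G$;
- at most $F$ edges withdrawn in step 2;
- at most $10P$ edges that ceased to be chosen.

The total damage thus grows by at most $2F$, and step 3 removes a largest damage. Assign one of $N$ counters to each existing block, reusing counters of removed blocks. Lemma 2.2 bounds every damage by $2F\lambda\le\epsilon Q$. ∎

**Claim 6.4.** *After every update, each pool has fewer than $2Q$ edges.*

*Proof.* Define the *excess* of a pool of size $s$ as $\max\{0,s-Q+1\}$. At most $N$ pools are nonempty. Step 2 raises the total excess by at most $F$.

Step 3 raises no excess. It adds at most $Q$ edges to a pool, and then either removes $Q$ edges or leaves fewer than $Q$.

As long as all excesses are at most $Q$, step 4 resets a largest one to zero. By Lemma 2.2 and induction, they are always at most $F\lambda\le Q$. ∎

*Proof of Lemma 6.2.* We verify each requirement in turn.

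*Left degrees.* Every edge of $A$ at $u$ lies in the pool or in a block of at most $Q$ edges. By Claim 6.4, $u$ has at least $\deg_A(u)/Q-2$ blocks. Each block contributes one edge to $A'$.

*Right degrees.* Since $Y\ge Q^2\ge PQ/\epsilon$, a right vertex has at most $(1+2\epsilon)Y/(PQ)$ bins. By Claim 6.3,
$$\deg_{A'}(v)\le(1+2\epsilon)(1+4\epsilon)Y/Q\le(1+7\epsilon)Y/Q.$$

*Slots.* Withdrawals are processed before insertions. So the number of edges to be stored at $v$ never exceeds $Y+\deg_{A'}(v)\le Y+2Y/Q\le(1+\epsilon)Y$. A free slot is therefore always available.

*Stream property.* An update performs at most five item operations. Each changes the chosen edge of at most $2P$ blocks. Hence at most $5\cdot2\cdot2P=F$ members of $A'$ change.

*Time.* An item operation inspects at most $2P$ bins. Each bin has $PQ$ slots, and each block has at most $Q$ edges. The remaining work is $O(Q)$ search-tree operations, each taking $O(\log N)=O(Q)$ time. ∎

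## 7 Putting Everything Together: Proof of Theorem 1.1

If $\gamma<1/n$, we can recompute the matching after every update in $\mathrm{poly}(n)\le\mathrm{poly}(1/\gamma)$ time. It exists by Hall's theorem. So assume that $\gamma\ge1/n$ and that $n$ is large. Set
$$\kappa=\lceil\log_2n\rceil+1,\qquad\epsilon=\frac{\gamma}{100\kappa},\qquad N=n^{10},$$
and define $Q$ by (2). Then $100\kappa/\gamma\le Q=O(\gamma^{-3}\log^5n)$, and $n^2Q^2\le N$.

**Weight Classes.** For $0\le k<\kappa$, class $k$ consists of the edges with $Q^{-k-1}<x_e\le Q^{-k}$. We ignore lighter edges. Their total weight at any vertex is at most $nQ^{-\kappa}\le1/Q$.

Replace each edge $e$ of class $k$ by $\lfloor x_eQ^{k+2}\rfloor$ parallel copies. This number lies between $Q$ and $Q^2$, so it is at least $(1-1/Q)x_eQ^{k+2}$.

At each right vertex, partition the copies of class $k$ into groups of size $Q^{k+1}$, all full except possibly the last. When a copy is deleted, fill the hole with a copy from the last group. Let $G_k$ be the multigraph of these copies, with the groups as its right vertices.

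To change a weight, we delete all copies of the edge and insert new ones. This causes $O(Q^2)$ updates to the graphs $G_k$.

**The Sparse Graph.** Apply Lemma 6.1 to every $G_k$. Let $H$ be the union of the outputs, with each group identified with its right vertex again.

Over all classes, a right vertex $v$ has at most $Qx(v)+\kappa$ nonempty groups. Also $(1+7\epsilon)^\kappa\le1+\gamma/8$. Therefore
$$\deg_H(v)\le(1+\gamma/8)\,Q\,\big(Q(1-\gamma)+\kappa\big)\le(1-3\gamma/4)Q^2.\tag{3}$$
For a left vertex $u$ with $x(u)\ge1$, we have
$$\deg_H(u)\ge(1-1/Q)^2Q^2-4\kappa\ge(1-\gamma/8)Q^2.\tag{4}$$

**The Matching.** Put $d=\lceil(1-\gamma/8)Q^2\rceil$. A left vertex is active when its degree in $H$ is at least $d$. Each active vertex $u$ selects $d$ of its edges in $H$, and $\Gamma(u)$ is the set of their right endpoints.

By (3), each right vertex lies in at most $d$ of these sets. Counting selected edges, every set $S$ of active vertices satisfies
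$$|\Gamma(S)|\ge\frac{1-\gamma/8}{1-3\gamma/4}\,|S|\ge(1+\gamma/2)|S|.$$
So Lemma 5.1 applies with slack $\gamma/2$. By (4), the matching it maintains covers every $u$ with $x(u)\ge1$. Its edges lie in the support of $x$.

After a weight update, we first update $H$ completely. We then deactivate all vertices that lost a selected edge. Finally we activate all inactive vertices of degree at least $d$, examining only those whose edges changed.

During this process the selected edges always lie within the old $H$ or within the new $H$. The hypotheses of Lemma 5.1 therefore hold throughout. There are $\mathrm{poly}(Q)$ activations and deactivations, each taking $\mathrm{poly}(Q)$ time. This proves Theorem 1.1. ∎

## 8 General Graphs: Proof of Theorem 1.3

We use the fractional algorithm of Bhattacharya, Henzinger and Nanongkai, in the formulation of Arar et al.

**Theorem 8.1** ([BHN17, ACC+18]). *There is a deterministic algorithm with $\mathrm{poly}\log n$ worst-case update time that explicitly maintains a fractional matching $z$ in a fully dynamic graph with the following property. For some $d_0=\mathrm{poly}\log n$, every edge $e$ either has $z_e\ge1/d_0$ or has an endpoint $v$ with $z(v)\ge2/3$.*

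Each stage below passes its net changes to the next, with decreases and removals first. Upper bounds on loads and degrees then hold in all intermediate states.

### 8.1 Mapping the Cover to Its Neighbors

Form a bipartite graph with left side $V$ and right side $V\times\{1,2\}$. For each ordered pair $(u,v)$ with $uv\in E$, join $u$ to both copies of $v$ with weight $\frac34z_{uv}$. Right loads are at most $3/4$, and a left vertex $u$ has load $\frac32z(u)$.

Theorem 1.1 with $\gamma=1/4$ maintains a set $C\supseteq\{u:z(u)\ge2/3\}$ and a map $\pi:C\to V$. Each $\pi(u)$ is a neighbor of $u$, and each vertex has at most two preimages.

### 8.2 Reducing the Maximum Degree to Two

Define the *height* $h(v)$ as the least $j\ge0$ such that $\pi^{-j}(v)$ contains a vertex with fewer than two preimages.

If $h(v)\ge j$, then $|\pi^{-j}(v)|=2^j$. Hence $h(v)\le\log_2n$. Moreover, $h(v)=0$ if $v$ has fewer than two preimages, and otherwise
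$$h(v)=1+\min\{h(w):\pi(w)=v\}.\tag{5}$$
Let $D$ consist of the edges $\{v,\pi(v)\}$ for all $v\in C$ of even height.

**Claim 8.2.** *The graph $D$ has maximum degree at most two and covers every vertex of $C$.*

*Proof.* The edges of $D$ at $v$ come from its preimages of even height, and from $v$ itself if $v\in C$ and $h(v)$ is even. There are three cases.

- If $h(v)=0$, then $v$ has at most one preimage, so its degree is at most two.
- If $h(v)$ is even and positive, then by (5) one of its two preimages has odd height. Its degree is again at most two.
- If $h(v)$ is odd, only its two preimages can contribute. By (5), one of them has even height, so the degree of $v$ is one or two.

In the first two cases, a vertex $v\in C$ is covered by $\{v,\pi(v)\}$. ∎

**Claim 8.3.** *Adding or removing one arc of $\pi$ changes $O(\log n)$ edges of $D$, and can be handled in $\mathrm{poly}\log n$ time.*

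*Proof.* Let $v$ be the head of the arc. The height of a vertex $w$ is determined by the preimage sets of the vertices in $\pi^{-i}(w)$ for $i\le\log_2n$. It can therefore change only if $w=\pi^i(v)$ for such an $i$.

There are $O(\log n)$ such vertices $w$. Set their heights to $0$ if they have fewer than two preimages, and to $\infty$ otherwise. Applying (5) to the latter vertices for $O(\log n)$ rounds computes the correct heights, as in the Bellman–Ford algorithm. ∎

### 8.3 Wrapping Up

Maintain a maximal matching $M_1$ of $D$. Every vertex that is covered by $D$ but free in $M_1$ picks one of its edges in $D$. The other endpoint of that edge is matched. Since $D$ has maximum degree two, each matched vertex is picked at most once.

Each edge of $M_1$, together with the picked edges that meet it, is thus a path with at most three edges. If it has three, drop the middle one. This gives vertex-disjoint paths of one or two edges that cover exactly $V(D)\supseteq C$. Each change to $D$ requires only a constant number of local changes.

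Finally, consider the edges with $z_e\ge1/d_0$. They form a graph of maximum degree at most $d_0$. Maintain a maximal matching $M_2$ among those of them that have no endpoint in $V(D)$. A change to one such edge, or to one member of $V(D)$, frees at most two vertices. We rematch these by scanning their at most $d_0$ neighbors.

The output consists of the paths above together with $M_2$. By Theorem 8.1, an edge with no endpoint in $V(D)$ has weight at least $1/d_0$, so it has an endpoint matched by $M_2$. The output therefore touches every edge of the graph.

There are a constant number of stages, and each takes polylogarithmic worst-case time per change to its input. This proves Theorem 1.3. ∎

## 9 Open Problems

**Removing the Extra Edge.** Can a maximal matching be maintained deterministically in polylogarithmic time? Our proof uses slack in an essential way, and graphs such as $K_{n,n}$ have none. Theorem 1.1 cannot extend to $\gamma=0$: on a long even cycle, moving all weight from one perfect matching to the other forces linear recourse in some update. A solution must therefore use the freedom to choose which vertices are covered.

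**The Dependence on the Slack.** Can Theorem 1.1 be achieved with $\tilde O(1/\gamma)$ update time? This would answer the question of [BBKS25] for all values of $\gamma$.
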